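\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cd}{cd}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title[The Shafarevich conjecture for the Fargues--Fontaine curve]{The geometric Shafarevich conjecture for the Fargues--Fontaine curve}
\author{Claude}
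\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the function field of the Fargues--Fontaine curve over an algebraically closed perfectoid field has free absolute Galois group. Over an arbitrary perfectoid field, we show that every finite split embedding problem over the function field is properly solvable, and that the geometric part of the absolute Galois group is free.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The absolute Galois group of a field of global nature is rarely known, but once enough constants have been adjoined it is expected to be as large as its cohomological dimension permits. The standard instance is Shafarevich's conjecture that the absolute Galois group of $\mathbb{Q}^{\mathrm{ab}}$ is a free profinite group. In this paper we prove the corresponding statement for the function field of the fundamental curve of $p$-adic Hodge theory.

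The model is the following theorem, known as the geometric Shafarevich conjecture. It is due to Douady, \cite{Douady}, in characteristic $0$, and to Harbater, \cite{Harbater}, and Pop, \cite{Pop}, in general. We write $G_k$ for the absolute Galois group of a field $k$, and $|k|$ for the cardinality of $k$.

\begin{thm}\label{classical}
Let $k$ be an algebraically closed field. Then $G_{k(t)}$ is a free profinite group of rank $|k|$.
\end{thm}

Let us recall the group theory behind results of this kind. A finite split embedding problem for a profinite group $\Pi$ consists of a finite semidirect product $G=N\rtimes\Gamma$ and a continuous surjection $\alpha:\Pi\to\Gamma$. It is nontrivial if $N\neq1$. A proper solution is a continuous surjection $\Pi\to G$ lifting $\alpha$.

\begin{definition}
Let $\kappa$ be an infinite cardinal. A profinite group is quasi-free of rank $\kappa$ if each of its nontrivial finite split embedding problems has exactly $\kappa$ proper solutions.
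\end{definition}

\begin{thm}[Harbater--Stevenson, {\cite[Theorem 2.1]{HS}}]\label{criterion}
A profinite group is free of infinite rank $\kappa$ if and only if it is quasi-free of rank $\kappa$ and projective, i.e.\ of cohomological dimension at most $1$.
\end{thm}

For $k(t)$, projectivity comes from Tsen's theorem, and the embedding problems are solved by patching and specialization.

Now let $E$ be a nonarchimedean local field, of either characteristic, with residue field $\mathbb{F}_q$ of characteristic $p$. Let $F$ be a perfectoid field containing $\mathbb{F}_q$. Fargues and Fontaine, \cite{FF}, attach to these data a regular noetherian scheme $X_F$ of dimension $1$, which in many respects behaves like a complete curve. Let $K_F$ be its function field. For $E=\mathbb{Q}_p$ and $F=\mathbb{C}_p^\flat$, this is the fraction field of Fontaine's ring $B_{\mathrm{cris}}^{\varphi=1}$. Our main result is the following.

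\begin{thm}\label{main}
If $F$ is algebraically closed, then $G_{K_F}$ is a free profinite group of rank $|F|$.
\end{thm}

In particular, there is a noncanonical isomorphism
\[
G_{\mathrm{Frac}(B_{\mathrm{cris}}^{\varphi=1})}\cong G_{\mathbb{C}(t)}\ .
\]
Note that no extension of $E$ is needed, although $E$ is the field of constants of $X_F$ and has cohomological dimension $2$. The archimedean counterpart of $X_F$ is the real conic without real points, whose function field is also known to have free absolute Galois group, cf.\ \cite{HaranJarden}.

There is a version over any $F$. A finite extension $F'/F$ gives a finite separable extension $K_{F'}/K_F$ of the same degree. For an arbitrary algebraic extension $F'/F$, we define $K_{F'}$ as the union of the fields attached to the finite subextensions. With $\bar F$ an algebraic closure of $F$, one has an exact sequence
\[
1\to G_{K_{\bar F}}\to G_{K_F}\to G_F\to1\ .
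\]

\begin{thm}\label{general}
Let $F$ be any perfectoid field containing $\mathbb{F}_q$.
\begin{enumerate}
\item[(i)] For every algebraic extension $F'/F$, the group $G_{K_{F'}}$ is quasi-free of rank $|F|$. In particular, every finite split embedding problem over $K_F$ has a proper solution, and every finite group is a Galois group over $K_F$.
\item[(ii)] The group $G_{K_{\bar F}}$ is free of rank $|F|$.
\end{enumerate}
\end{thm}

Let us say what was known, taking $F$ algebraically closed. Fargues and Fontaine proved that the \'etale fundamental group of $X_F$ is $G_E$, so the everywhere unramified quotient of $G_{K_F}$ is understood. Fargues, \cite{Fargues}, showed that the Brauer group of $X_F$ vanishes. He conjectured that $K_F$ is a $C_1$ field, and in particular that it has cohomological dimension $1$. The latter statement concerns the Brauer groups of all ramified covers of $X_F$, and is contained in Theorem \ref{main}. We do not prove the $C_1$ property of $K_F$ here.

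As $X_F$ is not of finite type over a field, Tsen's theorem and the specialization arguments used for Theorem \ref{classical} are not available. We work instead on the adic curve $\XX_F$, which has the same vector bundles as $X_F$.

The first step is to show that the completed residue fields of $\XX_F$ carry no noncommutative division algebras. We count equations in Witt vectors as in Lang's proof that $\mathbb{Q}_p^{\mathrm{nr}}$ is $C_1$, \cite{Lang}. At a general point of $\XX_F$, this count loses a constant factor which depends on the distance to the classical points. The factor does not depend on the form, and we remove it by substituting the form into itself. Next, the topological space $\XX_F$ has dimension $1$, so local splittings of an Azumaya algebra can be glued. This reduction follows Berkovich's treatment of ordinary analytic curves, \cite[\S6.1]{Berkovich}.

Finally, we solve embedding problems by inserting cyclic covers into a given cover near points where it splits. This is the patching method of Harbater and Pop, in an analytic form close to \cite[\S8.4]{SerreTopics} and \cite{Poineau}. As the curve is analytic from the start, no specialization is necessary.

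\section{The Fargues--Fontaine curve}

We collect the facts about the curve that will be used. References are \cite[Chapters 2, 6 and 7]{FF}, \cite[\S8.7]{KL} and \cite[\S II.1, \S II.2]{FS}.

Fix a uniformizer $\pi$ of $E$. For a perfect $\mathbb{F}_q$-algebra $R$, let $W_E(R)$ be the ring of ramified Witt vectors, which is $R[[\pi]]$ if $E$ has characteristic $p$. Its elements are uniquely of the form $\sum_{j\geq0}[a_j]\pi^j$ with $a_j\in R$. Let $\mm_F\subset\OO_F$ be the maximal ideal, choose $0\neq\varpi\in\mm_F$, and put
\[
A_F=W_E(\OO_F)\ ,\qquad Y_F=\Spa(A_F,A_F)\setminus\{\pi[\varpi]=0\}\ ,\qquad \XX_F=Y_F/\varphi^{\mathbb{Z}}\ ,
\]
where $A_F$ has the $(\pi,[\varpi])$-adic topology and $\varphi$ is the Frobenius. Then $\XX_F$ is a quasicompact and quasiseparated adic space over $E$, and $Y_F\to\XX_F$ is a local isomorphism. The schematic curve is
\[
X_F=\Proj\bigoplus_{n\geq0}\OO(Y_F)^{\varphi=\pi^n}\ .
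\]
For a point $z$ of $Y_F$ or $\XX_F$, we write $H(z)$ for the completed residue field. It does not change if $z$ is replaced by its generalization of rank $1$.

\begin{thm}\label{facts}
\begin{enumerate}
\item[(i)] The scheme $X_F$ is integral, regular and noetherian of dimension $1$. One has $H^0(X_F,\OO)=E$, and $H^0(X_F,\OO(1))$ is in bijection with $\mm_F$. The residue field $k(x)$ of a closed point is perfectoid, and its tilt is a finite extension of $F$.
\item[(ii)] There is a morphism of locally ringed spaces $\iota:\XX_F\to X_F$, and $\mathcal{V}\mapsto\mathcal{V}^\ad=\iota^*\mathcal{V}$ is an equivalence between the tensor categories of vector bundles.
\item[(iii)] The preimage of a closed point $x\in X_F$ is a single point $z$. It has rank $1$, and the completed local rings at $x$ and $z$ agree. In particular, $H(z)=k(x)$.
\item[(iv)] If $F'/F$ is finite, then $X_{F'}\to X_F$, $\XX_{F'}\to\XX_F$ and $Y_{F'}\to Y_F$ are finite \'etale of degree $[F':F]$, compatibly with $\iota$. They are Galois with group $\Gal(F'/F)$ if $F'/F$ is Galois. The fibre over a closed point $x$ is the spectrum of the finite \'etale $k(x)$-algebra with tilt $k(x)^\flat\otimes_FF'$.
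\end{enumerate}
\end{thm}

We also need Weierstrass factorization.

\begin{thm}[{\cite[\S2.2, \S2.4]{FF}}]\label{weierstrass}
Assume that $F$ is algebraically closed.
\begin{enumerate}
\item[(i)] For $0\neq b\in\mm_F$, the quotient $A_F/(\pi-[b])$ is a valuation ring with algebraically closed fraction field.
\item[(ii)] Let $a=\sum[a_j]\pi^j\in A_F$, and assume that $a_s$ is the first coefficient which is a unit. Then $a=u\prod_{l=1}^s(\pi-[b_l])$ with $u\in A_F^\times$ and $b_l\in\mm_F$.
\end{enumerate}
\end{thm}

In the rest of this section, we prove three preliminary statements.

\begin{lem}\label{cardinality}
One has $|K_F|=|F|$.
\end{lem}

\begin{proof}
Expanding in powers of $\varpi$ gives a bijection $\OO_F\cong(\OO_F/\varpi)^{\mathbb{N}}$, so $|F|^{\aleph_0}=|F|$. Hence $A_F$ has cardinality $|F|$, and so does the Fr\'echet completion $\OO(Y_F)$ of $A_F[1/\pi[\varpi]]$. This gives $|K_F|\leq|F|$. For the converse, divide the sections of $\OO(1)$ by a fixed nonzero one.
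\end{proof}

\begin{prop}\label{dimension}
For every sheaf of abelian groups $\mathcal{F}$ on the topological space $\XX_F$, one has $H^2(\XX_F,\mathcal{F})=0$.
\end{prop}

\begin{proof}
The space is spectral, and the cohomological dimension of a spectral space is at most its Krull dimension, \cite[Corollary 4.6]{Scheiderer}. In an analytic adic space, the generalizations of a point of rank $r$ form a chain with $r$ elements. So it suffices to see that all points of $Y_F$ have rank at most $2$.

Let $E_\infty$ be the completion of $E(\pi^{1/p^\infty})$. Every point of $Y_F$ lifts to a point of the same rank of $Y_F\times_EE_\infty$. This space is perfectoid, and its tilt is the perfection of the punctured open unit disc over $F$, \cite[Proposition II.1.1]{FS}. Tilting preserves the underlying topological space, \cite[Theorem 6.3]{Scholze}, and hence the ranks of points. The points of a disc over $\Spa(F,\OO_F)$ have rank at most $2$.
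\end{proof}

Algebras are associative and unital in the following lemma.

\begin{lem}\label{idempotents}
\begin{enumerate}
\item[(i)] Let $H$ be a complete nonarchimedean field, and let $H_i\supset H_0$ be a directed system of complete, nontrivially valued subfields with dense union. Let $B$ be a finite-dimensional $H_0$-algebra. Then every idempotent of $B\otimes H$ is conjugate to an idempotent of some $B\otimes H_i$.
\item[(ii)] Let $\cB$ be an $\OO_{\XX_F}$-algebra which is a vector bundle, and let $z\in\XX_F$. Then every idempotent of $\cB\otimes H(z)$ is conjugate to the value at $z$ of an idempotent section of $\cB$ over a neighborhood of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
For an element $e_0$ of a complete topological ring, put $\delta=e_0^2-e_0$ and
\[
e=e_0+(2e_0-1)\sum_{k\geq1}\frac12\binom{2k}{k}(-\delta)^k\ .
\]
The coefficients are integers, and formally $2e-1=(2e_0-1)(1+4\delta)^{-1/2}$. As $(2e_0-1)^2=1+4\delta$, the identity $e^2=e$ holds in the $\delta$-adic completion of the polynomial ring $\mathbb{Z}[e_0]$. Hence it holds in every nonarchimedean Banach algebra in which $\delta$ is topologically nilpotent. If $e_0$ is close to an idempotent $\bar e$, then so is $e$. In that case $u=e\bar e+(1-e)(1-\bar e)$ is close to $1$, and $u\bar eu^{-1}=e$. Choosing $e_0$ in some $B\otimes H_i$ proves (i).

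In (ii), the residue field of $z$ is dense in $H(z)$, so we can take for $e_0$ a section of $\cB$ over an affinoid neighborhood $U$ of $z$. We may assume that $\cB$ is free on $U$. After multiplying a basis by a power of $\pi$, its structure constants lie in $\OO^+(U)$. If $e_0(z)$ is close enough to $\bar e$, then the coordinates of $\delta$ have absolute value at most $|\pi|$ at $z$. This is an open condition, so after shrinking $U$ they lie in $\pi\OO^+(U)$. Then $\delta$ is topologically nilpotent in $\cB(U)$, and $e$ is the desired section.
\end{proof}

\section{Completed residue fields}

In this section, $F$ is algebraically closed. Fix a point $z\in Y_F$ of rank $1$, and put $H=H(z)$. The point gives a multiplicative seminorm $|\cdot|$ on $A_F$ which is bounded by $1$, and
\[
0<\rho:=|\pi|<1\ .
\]
The fraction field of the image of $A_F$ is dense in $H$. For $x\in H^n$, put $\|x\|=\max_i|x_i|$.

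\begin{definition}
A form $f\in H[T_1,\ldots,T_n]$ of degree $d\geq1$ is definite if there is $c>0$ such that $|f(x)|\geq c\|x\|^d$ for all $x\in H^n$.
\end{definition}

\begin{lem}\label{linear}
There is a real number $\lambda$, depending only on $z$, such that $n\leq\lambda d$ for every definite form of degree $d$ in $n$ variables.
\end{lem}

\begin{proof}
A form stays definite if its coefficients are changed by elements of absolute value less than $c$, or if it is multiplied by a nonzero scalar. We may therefore assume that $f$ is the image of a form with coefficients in $A_F$, again denoted $f$. Put
\[
r=\inf_{b\in\mm_F}|\pi-[b]|\ ,
\]
so that $0\leq r\leq\rho$.

Assume first that $r=0$. We claim that $n\leq1$. Choose $b$ with $|\pi-[b]|<\min(c,\rho)$; then $b\neq0$. If $n\geq2$, then by Theorem \ref{weierstrass} (i) the form $f$ has a zero over $A_F/(\pi-[b])$ with one coordinate equal to $1$. Lift it to $x\in A_F^n$, keeping this coordinate equal to $1$. Then $\|x\|=1$ and $|f(x)|\leq|\pi-[b]|<c$, a contradiction.

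Now assume that $r>0$. For an integer $D\geq1$, consider the vector $x$ with coordinates
\[
x_i=\sum_{j=0}^{D-1}[a_{ij}]\pi^j\ ,\qquad 1\leq i\leq n\ ,
\]
where the $a_{ij}$ are indeterminates. Computing in $W_E(\OO_F[a_{ij}^{1/p^\infty}])$, write
\[
f(x)=\sum_{m\geq0}[g_m]\pi^m\ ,\qquad g_m\in\OO_F[a_{ij}^{1/p^\infty}]\ .
\]
Multiplying all $a_{ij}$ by a new indeterminate $t$ multiplies $x$ by $[t]$ and $f(x)$ by $[t^d]$. Hence $g_m$ is homogeneous of degree $d$, and a suitable $p$-power of $g_m$ is an ordinary form of positive degree, possibly zero. It follows that the $nD-1$ equations
\[
g_0=g_1=\ldots=g_{nD-2}=0
\]
have a solution in $\mathbb{P}^{nD-1}(F)$. Choose homogeneous coordinates $a_{ij}\in\OO_F$ for it, one of which is a unit, and let $x\in A_F^n$ be the resulting vector. Then $f(x)\in\pi^{nD-1}A_F$, so $|f(x)|\leq\rho^{nD-1}$.

By Theorem \ref{weierstrass} (ii), some $x_i$ is the product of a unit and fewer than $D$ elements of the form $\pi-[b]$. Units of $A_F$ have absolute value $1$, so $\|x\|\geq r^D$. Therefore
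\[
c\,r^{dD}\leq\rho^{nD-1}\ .
\]
Letting $D\to\infty$ gives $n\leq\lambda d$ with $\lambda=\log r/\log\rho$.
\end{proof}

\begin{prop}\label{definite}
A definite form over $H$ of degree $d$ has at most $d$ variables.
\end{prop}

\begin{proof}
Let $f$ be definite of degree $d$ in $n$ variables. Put $f_1=f$ and
\[
f_{k+1}(x^{(1)},\ldots,x^{(n)})=f\big(f_k(x^{(1)}),\ldots,f_k(x^{(n)})\big)\ ,
\]
where the $x^{(i)}$ are disjoint sets of variables. By induction, $f_k$ is definite of degree $d^k$ in $n^k$ variables. Lemma \ref{linear} gives $n^k\leq\lambda d^k$ for all $k$, so $n\leq d$.
\end{proof}

\begin{cor}\label{local}
Every finite extension of $H$ has trivial Brauer group.
\end{cor}

\begin{proof}
Let $H'/H$ have degree $s$, and let $\Delta$ be a central division algebra of dimension $m^2$ over $H'$. Then $f=N_{H'/H}\circ\mathrm{Nrd}$ is a form of degree $ms$ on the $H$-vector space $\Delta$, which has dimension $m^2s$. As $H$ is complete, its absolute value extends to $\Delta$, and the extension is $|f|^{1/ms}$. All norms on a finite-dimensional $H$-vector space are equivalent, so $f$ is definite. Thus $m^2s\leq ms$, i.e.\ $m=1$.
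\end{proof}

\section{The Brauer group}

Now let $F$ be arbitrary again. The goal of this section is the following result.

\begin{thm}\label{brauer}
Let $L$ be a finite \'etale $K_F$-algebra, and let $\Lambda$ be an Azumaya algebra of rank $m^2$ over $L$. Then there is a finite Galois extension $F'/F$ such that
\[
\Lambda\otimes_{K_F}K_{F'}\cong M_m(L\otimes_{K_F}K_{F'})\ .
\]
\end{thm}

In the proof, we are free to replace $F$ by a finite extension and all data by their base change. Let $\cR$ be the integral closure of $\OO_{X_F}$ in $L$. As $L$ is \'etale over $K_F$, this is a vector bundle, and its formation commutes with the base change by Theorem \ref{facts} (iv).

\begin{lem}\label{extend}
After a finite extension of $F$, there is an Azumaya algebra $\cA$ over $\cR$ with generic fibre $\Lambda$.
\end{lem}

\begin{proof}
Such an algebra exists outside a finite set $S$ of closed points. For $x\in S$, the completion $\hat K_x$ of $K_F$ is a complete discretely valued field with perfect residue field. Its maximal unramified extension is $C_1$ by \cite[Theorem 12]{Lang}. Hence $\Lambda$ splits after tensoring over $K_F$ with a finite unramified extension of $\hat K_x$. Let $k'_x/k(x)$ be the corresponding extension of residue fields.

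By \cite[Theorem 3.7]{Scholze}, tilting is an equivalence between the finite extensions of $k(x)$ and those of $k(x)^\flat$. Let $F'/F$ be a finite Galois extension containing the tilts of all $k'_x$. By Theorem \ref{facts} (iv), the residue field of every point of $X_{F'}$ above $x$ contains a copy of $k'_x$ over $k(x)$.

We may therefore assume that $\Lambda\otimes\hat K_x\cong M_m(L\otimes\hat K_x)$ for all $x\in S$. Now extend $\cA$ across $x$ by requiring its completed stalk to be $M_m(\cR\otimes\hat\OO_{X_F,x})$.
\end{proof}

Fix such an $\cA$. A splitting module on an open subset $U\subset\XX_F$ is a left $\cA^\ad|_U$-module which is locally free of rank $m$ over $\cR^\ad|_U$. We say that $\cA$ splits at $z\in\XX_F$ if
\[
\cA^\ad\otimes H(z)\cong M_m(\cR^\ad\otimes H(z))\ .
\]

\begin{lem}\label{open}
The algebra $\cA$ splits at $z$ if and only if there is a splitting module on a neighborhood of $z$.
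\end{lem}

\begin{proof}
An Azumaya algebra of rank $m^2$ acting on a free module of rank $m$ is its endomorphism algebra, which gives one direction. Conversely, apply Lemma \ref{idempotents} (ii) to the diagonal matrix $\mathrm{diag}(1,0,\ldots,0)$, and let $e$ be the resulting idempotent. The stalk $\cR^\ad_z$ is finite over the local ring $\OO_{\XX_F,z}$, hence semilocal. The finite projective $\cR^\ad_z$-module $\cA^\ad_ze$ has rank $m$ at all maximal ideals, as one sees after tensoring with $H(z)$. So it is free of rank $m$, and a basis extends to a basis of $\cA^\ad e$ near $z$.
\end{proof}

\begin{lem}\label{everywhere}
After a finite extension of $F$, the algebra $\cA$ splits at every point of $\XX_F$.
\end{lem}

\begin{proof}
For $F'/F$ finite Galois inside $\bar F$, the set of points of $\XX_{F'}$ at which $\cA$ does not split is Galois invariant, and closed by Lemma \ref{open}. Its image $Z_{F'}\subset\XX_F$ is closed, and these images decrease as $F'$ grows. By quasicompactness, it suffices to show that their intersection is empty. Splitting depends only on the completed residue field, so it is enough to show that the intersection contains no point of rank $1$.

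Let $z\in Y_F$ have rank $1$, and choose a compatible system of points $z_{F'}\in Y_{F'}$ above $z$. They define a multiplicative seminorm on $\bigcup_{F'}A_{F'}$, which extends by continuity to the $(\pi,[\varpi])$-adic completion. This completion is $A_C$, where $C$ is the completion of $\bar F$. We get a point $\bar z\in Y_C$ such that $\bigcup_{F'}H(z_{F'})$ is dense in $H(\bar z)$.

The ring $\cR^\ad\otimes H(\bar z)$ is artinian, and its residue fields have trivial Brauer group by Corollary \ref{local}. Hence $\cA^\ad\otimes H(\bar z)$ is a matrix algebra over it. By Lemma \ref{idempotents} (i), a conjugate of $\mathrm{diag}(1,0,\ldots,0)$ lies in $\cA^\ad\otimes H(z_{F'})$ for some $F'$. The left ideal which it generates is free of rank $m$, so $\cA$ splits at the image of $z_{F'}$ in $\XX_{F'}$. As $\Gal(F'/F)$ acts transitively on the fibres of $\XX_{F'}\to\XX_F$, the image of $z$ does not lie in $Z_{F'}$.
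\end{proof}

\begin{proof}[Proof of Theorem \ref{brauer}]
By the preceding lemmas, we may assume that splitting modules exist locally on $\XX_F$. By Morita theory, two splitting modules have stalks at $z$ which differ by an invertible $\cR^\ad_z$-module. This ring is semilocal, so the stalks are isomorphic, and an isomorphism extends to a neighborhood of $z$. The sheaf of automorphisms of a splitting module is $(\cR^\ad)^\times$.

Thus splitting modules form a gerbe on the topological space $\XX_F$, banded by $(\cR^\ad)^\times$. Its class lies in $H^2(\XX_F,(\cR^\ad)^\times)$, which vanishes by Proposition \ref{dimension}. Hence there is a splitting module on all of $\XX_F$.

This module is a vector bundle, so by Theorem \ref{facts} (ii) it is $\mathcal{M}^\ad$ for a vector bundle $\mathcal{M}$ on $X_F$ with an action of $\cA$. If $L_i$ is a field factor of $L$, with idempotent $e_i\in H^0(X_F,\cR)$, then $e_i\mathcal{M}$ has rank $m[L_i:K_F]$, since this holds on $\XX_F$. So the generic fibre of $\mathcal{M}$ is a $\Lambda$-module which is free of rank $m$ over $L$, and $\Lambda\cong M_m(L)$.
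\end{proof}

\begin{cor}\label{projective}
The group $G_{K_{\bar F}}$ is projective.
\end{cor}

\begin{proof}
A central simple algebra over a finite separable extension of $K_{\bar F}$ is defined over a finite separable extension of $K_{F'}$ for some finite $F'/F$. It is therefore split, by Theorem \ref{brauer}. This gives $\cd_\ell G_{K_{\bar F}}\leq1$ for every prime $\ell$ different from the characteristic of $E$, \cite[II.2.3, Proposition 4]{SerreGC}. In characteristic $p$, the bound $\cd_p\leq1$ holds for every field, \cite[II.2.2, Proposition 3]{SerreGC}.
\end{proof}

\section{Patching}

In this section, we abbreviate $X=X_F$, $\XX=\XX_F$ and $K=K_F$. We will modify a cover near points at which it splits completely, and first check that there are enough of these. If $F$ is algebraically closed, every unramified point has this property.

\begin{lem}\label{split}
Let $L/K$ be a finite Galois extension. Then at least $|F|$ closed points of $X$ split completely in $L$.
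\end{lem}

\begin{proof}
Let $P$ be the minimal polynomial of a nonzero primitive element of $L/K$. Choose a nonempty finite set $S$ of closed points such that $X\setminus S=\Spec R$ is affine, $P\in R[T]$, and both $P(0)$ and the discriminant of $P$ are units of $R$. Let $\Sigma$ be the set of closed points outside $S$ which split completely. If $a\in K$ and $P(a)$ vanishes at a closed point $x\notin S$, then $a$ is regular at $x$ and $P$ has a simple root in $k(x)$. As $L/K$ is Galois, this implies $x\in\Sigma$.

We first show that $|\Sigma|\geq|E|$. Choose $a\in K$ with a pole at each point of $S$, of higher order than the poles of the coefficients of $P$. For $t\in E^\times$, the function $P(ta)$ has a pole at each point of $S$. It also has a zero, for otherwise its inverse would lie in $H^0(X,\OO)=E$. This zero lies in $\Sigma$. On the other hand, a fixed $x\in\Sigma$ is a zero of $P(ta)$ for only finitely many $t$. Indeed, it is never a zero if $a$ has a zero or a pole at $x$, and otherwise $t\,a(x)$ has to be a root of $P$ in $k(x)$. This proves the claim.

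Now let $a$ run through the elements of $R$ with $P(a)\neq0$. The divisor of $P(a)$ is supported in $S\cup\Sigma$, and it determines $P(a)$ up to $E^\times$. As $a\mapsto P(a)$ has finite fibres, we get $|R|\leq|\Sigma|\cdot|E|=|\Sigma|$. Finally, $|R|=|K|=|F|$ by Lemma \ref{cardinality}.
\end{proof}

We use the following notation. Let $G$ be a finite group, let $J\subset G$ be a subgroup, and let $\cS$ be a commutative $\OO$-algebra with an action of $J$, where $\OO$ is a ring or a sheaf of rings. Put
\[
\Ind_J^G\cS=\{s:G\to\cS\mid s(jg)=j\,s(g)\ \text{for all}\ j\in J,\ g\in G\}\ ,
\]
with $G$ acting by right translation. A trivialization of $\cS$ is an $\OO$-algebra map $\epsilon:\cS\to\OO$ such that $s\mapsto(\epsilon(js))_{j\in J}$ is an isomorphism $\cS\cong\prod_J\OO$. It induces the $G$-equivariant isomorphism
\[
\Ind_J^G\cS\cong\prod_G\OO\ ,\qquad s\mapsto\epsilon\circ s\ .
\]
If $\cS$ is a $J$-Galois algebra, every $\OO$-algebra map $\cS\to\OO$ is a trivialization.

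The pieces that we insert are pulled back from the projective line.

\begin{lem}\label{blocks}
Let $J$ be a finite cyclic group. For every sufficiently large finite separable extension $E'/E$, there is a finite free $E'[T]$-algebra $S_J$ with an action of $J$, with the following properties.
\begin{enumerate}
\item[(i)] The algebra $S_J\otimes_{E'[T]}E'((T))$ is a Galois field extension of $E'((T))$ with group $J$, generated by a root of an Eisenstein polynomial.
\item[(ii)] For $i\gg0$, the base change of $S_J$ to $E'\langle\pi^{-i}T^{-1}\rangle[T]$ has a trivialization.
\end{enumerate}
\end{lem}

\begin{proof}
Over the algebraic closure of the prime field of $E$, there is a $J$-Galois cover of $\mathbb{P}^1$ which is totally ramified at $0$ and unramified at $\infty$. If the order $m$ of $J$ is invertible, extract an $m$-th root of $T/(T-1)$. If $m$ is a power of the characteristic, take the Artin--Schreier--Witt cover defined by the Witt vector $(T^{-1},0,\ldots,0)$. In general, take the compositum of two such covers.

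For $E'$ large enough, the cover and the action are defined over $E'$, and $\infty$ splits completely. Let $S_J$ be the ring of functions on the preimage of $\mathbb{A}^1_{E'}$. Then (i) holds. By the implicit function theorem, the cover is \'etale and has a section over the disc $\{|T|\geq|\pi|^{-i}\}$ around $\infty$ for $i\gg0$. This gives (ii).
\end{proof}

\begin{prop}\label{patching}
Let $L/K$ be a finite Galois extension with group $\Gamma$, and let $G=N\rtimes\Gamma$ be finite. Let $E'/E$ be a finite Galois extension for which Lemma \ref{blocks} holds for all cyclic subgroups of $N$. Let $x_n$, $n\in N$, be distinct closed points of $X$ which split completely in $LE'$.

Then there is a continuous homomorphism $\beta:G_K\to G$ lifting $G_K\to\Gamma$ such that, for every $n\in N$, the image of an inertia group at $x_n$ is conjugate to $\langle n\rangle$.
\end{prop}

\begin{proof}
Let $\cR$ be the integral closure of $\OO_X$ in $L$. Let $z_n\in\XX$ be the point above $x_n$, and let $\xi_n\in K$ be a uniformizer at $x_n$. Choose quasicompact open neighborhoods $D_n$ of the $z_n$ with the following properties.
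\begin{enumerate}
\item[(a)] The $D_n$ are pairwise disjoint.
\item[(b)] The function $\xi_n$ is regular on $D_n$ and invertible on $D_n\setminus\{z_n\}$.
\item[(c)] There is a trivialization $\epsilon_n$ of $\cR^\ad|_{D_n}$, and there is an $E$-algebra map $E'\to\OO(D_n)$.
\end{enumerate}
Here (a) is possible because two points of a spectral space without a common generalization have disjoint neighborhoods. Condition (b) holds on the preimage of a small Zariski neighborhood of $x_n$. For (c), note that $\cR^\ad$ and $E'\otimes_E\OO_\XX$ are Galois algebras near $z_n$, whose fibres at $z_n$ are products of copies of $H(z_n)$. By Lemma \ref{idempotents} (ii), each of them has a direct factor of rank $1$ near $z_n$, and we project onto it.

The complement of $\bigcup_nD_n$ is quasicompact and does not contain the closed points $z_n$. So it lies in a quasicompact open subset $U$ containing none of the $z_n$. The intersection $U\cap D_n$ is quasicompact and $\xi_n$ is invertible on it. Hence there is $j$ such that $|\xi_n|\geq|\pi|^j$ on $U\cap D_n$ for all $n$. Take $i$ as in Lemma \ref{blocks} (ii) for all groups $\langle n\rangle$, and define
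\[
\cS_n=S_{\langle n\rangle}\otimes_{E'[T]}\OO_{D_n}\ ,\qquad T\mapsto\pi^{-i-j}\xi_n\ .
\]
On $U\cap D_n$, the element $\pi^{-i}T^{-1}$ maps to $\pi^j/\xi_n\in\OO^+(U\cap D_n)$. Therefore $\cS_n$ has a trivialization $\eta_n$ over $U\cap D_n$.

Consider the algebra $\Ind_\Gamma^G\cR^\ad$ on $U$, and the algebra $\Ind_{\langle n\rangle}^G\cS_n$ on $D_n$. Over $U\cap D_n$, the trivializations $\epsilon_n$ and $\eta_n$ identify both with $\prod_G\OO$. There are no triple intersections, so these algebras glue to a commutative $\OO_\XX$-algebra with an action of $G$, which is a vector bundle of rank $|G|$. By Theorem \ref{facts} (ii), it is $\cB^\ad$ for a finite locally free $\OO_X$-algebra $\cB$ with an action of $G$.

Write $g\mapsto\bar g$ for the projection $G\to\Gamma$. Send a section $a$ of $\cR^\ad$ to the function
\[
g\mapsto\bar g\,a\quad\text{over}\ U\ ,\qquad g\mapsto\epsilon_n(\bar g\,a)\quad\text{over}\ D_n\ .
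\]
These functions lie in the respective induced algebras, and they correspond to each other under the gluing. We get a $G$-equivariant algebra map $\cR^\ad\to\cB^\ad$, and hence a $G$-equivariant map from $L$ to the generic fibre $M$ of $\cB$.

By Theorem \ref{facts} (iii), the completed stalk of $\cB$ at $x_n$ can be computed on $D_n$. This gives
\[
M\otimes_K\hat K_{x_n}\cong\Ind_{\langle n\rangle}^G\big(S_{\langle n\rangle}\otimes_{E'[T]}\hat K_{x_n}\big)\ .
\]
As $T$ maps to a uniformizer of $\hat K_{x_n}$, an Eisenstein polynomial over $E'[[T]]$ stays Eisenstein. So the algebra in parentheses is a totally ramified Galois field extension of $\hat K_{x_n}$ with group $\langle n\rangle$. In particular, $M$ becomes a $G$-Galois algebra after a field extension, and is therefore a $G$-Galois algebra over $K$. The map $L\to M^N$ is a map of $\Gamma$-Galois algebras, hence an isomorphism.

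Choose a $K$-algebra map from $M$ to the separable closure of $K$ which extends the inclusion of $L$. It defines a homomorphism $\beta:G_K\to G$ lifting $G_K\to\Gamma$, and the description of $M\otimes_K\hat K_{x_n}$ gives the claim about inertia groups.
\end{proof}

\section{The absolute Galois group}

It remains to see that the solutions just constructed are proper, and to count them. Properness is forced by the ramification.

\begin{lem}\label{jordan}
Let $N$ be a normal subgroup of a finite group $G$. Let $J\subset G$ be a subgroup which surjects onto $G/N$ and contains a $G$-conjugate of every element of $N$. Then $J=G$.
\end{lem}

\begin{proof}
Let $n\in N$, and assume $gng^{-1}\in J$. Writing $g=ju$ with $j\in J$ and $u\in N$, we find $unu^{-1}\in J\cap N$. So $J\cap N$ meets every conjugacy class of $N$. By Jordan's lemma, a finite group is not the union of the conjugates of a proper subgroup. Hence $N\subset J$, and $J=G$.
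\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
(i) Put $\Omega=K_{F'}$, and consider a nontrivial finite split embedding problem, given by $G=N\rtimes\Gamma$ and $\alpha:G_\Omega\to\Gamma$. We have $|\Omega|=|F|$ by Lemma \ref{cardinality}. So $\Omega$ has at most $|F|$ finite Galois extensions, and there are at most $|F|$ proper solutions.

After replacing $F$ by a finite extension inside $F'$, we may assume that $\alpha$ is the restriction of a surjection $G_{K_F}\to\Gamma$, corresponding to an extension $L/K_F$. Choose $E'$ as in Proposition \ref{patching}, and let $\Sigma$ be the set of closed points of $X_F$ which split completely in $LE'$. By Lemma \ref{split}, $|\Sigma|\geq|F|$.

Fix $1\neq n_0\in N$. Given $x\in\Sigma$, choose distinct points $x_n\in\Sigma$, $n\in N$, with $x_{n_0}=x$, and let $\beta_x:G_{K_F}\to G$ be given by Proposition \ref{patching}. By Theorem \ref{facts} (iv), the extension $\Omega/K_F$ is unramified at all closed points, so $G_\Omega$ contains all inertia groups. Hence $\beta_x(G_\Omega)$ contains a conjugate of every element of $N$. It also surjects onto $\Gamma$. By Lemma \ref{jordan}, $\beta_x|_{G_\Omega}$ is a proper solution.

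The restriction $\beta_x|_{G_\Omega}$ determines the set of closed points at which $\beta_x$ is ramified. This set is finite and contains $x$. So the map $x\mapsto\beta_x|_{G_\Omega}$ has finite fibres, and there are at least $|F|$ proper solutions.

(ii) By part (i) and Corollary \ref{projective}, the group $G_{K_{\bar F}}$ is quasi-free of rank $|F|$ and projective. Now apply Theorem \ref{criterion}.
\end{proof}

Theorem \ref{main} is the case $F=\bar F$. We end with two consequences, the second of which has the same form as Shafarevich's original conjecture.

\begin{cor}
\begin{enumerate}
\item[(i)] For every $F$ and every prime $\ell$, one has $\cd_\ell G_{K_F}\leq\cd_\ell G_F+1$.
\item[(ii)] If $F$ is algebraically closed, then every abelian extension of $K_F$ has free absolute Galois group. This applies in particular to $K_F(\mu_\infty)$ and to $K_F^{\mathrm{ab}}$.
\end{enumerate}
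\end{cor}

\begin{proof}
Part (i) follows from the Hochschild--Serre spectral sequence for the extension of $G_F$ by $G_{K_{\bar F}}$. For part (ii), a closed normal subgroup with abelian quotient in a free profinite group of infinite rank is again free, \cite[\S25.4]{FJ}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Berkovich}
V.~G. Berkovich.
\newblock \'Etale cohomology for non-Archimedean analytic spaces.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 78:5--161, 1993.

\bibitem{Douady}
A.~Douady.
\newblock D\'etermination d'un groupe de Galois.
\newblock {\em C. R. Acad. Sci. Paris}, 258:5305--5308, 1964.

\bibitem{Fargues}
L.~Fargues.
\newblock $G$-torseurs en th\'eorie de Hodge $p$-adique.
\newblock {\em Compos. Math.}, 156:2076--2110, 2020.

\bibitem{FF}
L.~Fargues and J.-M. Fontaine.
\newblock Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique.
\newblock {\em Ast\'erisque}, 406, 2018.

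\bibitem{FS}
L.~Fargues and P.~Scholze.
\newblock Geometrization of the local Langlands correspondence.
\newblock arXiv:2102.13459.

\bibitem{FJ}
M.~D. Fried and M.~Jarden.
\newblock {\em Field arithmetic}.
\newblock Third edition, Springer, Berlin, 2008.

\bibitem{HaranJarden}
D.~Haran and M.~Jarden.
\newblock The absolute Galois groups of finite extensions of $\mathbb{R}(t)$.
\newblock {\em Arch. Math.}, 89:524--529, 2007.

\bibitem{Harbater}
D.~Harbater.
\newblock Fundamental groups and embedding problems in characteristic $p$.
\newblock In {\em Recent developments in the inverse Galois problem}, Contemp. Math. 186, pages 353--369. Amer. Math. Soc., 1995.

\bibitem{HS}
D.~Harbater and K.~F. Stevenson.
\newblock Local Galois theory in dimension two.
\newblock {\em Adv. Math.}, 198:623--653, 2005.

\bibitem{KL}
K.~S. Kedlaya and R.~Liu.
\newblock Relative $p$-adic Hodge theory: foundations.
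\newblock {\em Ast\'erisque}, 371, 2015.

\bibitem{Lang}
S.~Lang.
\newblock On quasi algebraic closure.
\newblock {\em Ann. of Math. (2)}, 55:373--390, 1952.

\bibitem{Poineau}
J.~Poineau.
\newblock Raccord sur les espaces de Berkovich.
\newblock {\em Algebra Number Theory}, 4:297--334, 2010.

\bibitem{Pop}
F.~Pop.
\newblock \'Etale Galois covers of affine smooth curves. The geometric case of a conjecture of Shafarevich. On Abhyankar's conjecture.
\newblock {\em Invent. Math.}, 120:555--578, 1995.

\bibitem{Scheiderer}
C.~Scheiderer.
\newblock Quasi-augmented simplicial spaces, with an application to cohomological dimension.
\newblock {\em J. Pure Appl. Algebra}, 81:293--311, 1992.

\bibitem{Scholze}
P.~Scholze.
\newblock Perfectoid spaces.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 116:245--313, 2012.

\bibitem{SerreGC}
J.-P. Serre.
\newblock {\em Galois cohomology}.
\newblock Springer, Berlin, 1997.

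\bibitem{SerreTopics}
J.-P. Serre.
\newblock {\em Topics in Galois theory}.
\newblock Jones and Bartlett, Boston, 1992.

\end{thebibliography}

\end{document}
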